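\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\RR}{\mathbb R}
\newcommand{\D}{\mathrm d}
\newcommand{\E}{\mathrm e}
\newcommand{\I}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\K}{\mathcal K}

\begin{document}

\title{\bf Global bifurcation of Stokes waves on flows \\ with counter-currents and extreme waves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Steady periodic gravity waves on water of finite depth are considered for an arbitrary Lipschitz vorticity distribution and fixed Bernoulli's constant. Counter-currents and overhanging profiles are allowed. We prove that, away from surface stagnation, all such waves are uniformly smooth. It follows that the Stokes waves bifurcating at the largest root of the dispersion equation form a global continuum. Under a non-degeneracy assumption on shear flows, it either returns to another shear flow or reaches an extreme wave with a corner of $120^\circ$, a self-touching wave, a solitary wave or a bore. A return does occur for linear vorticity, and a sharp condition excluding it is given. Extreme waves with counter-currents are obtained near shear flows whose surface is at rest.
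\end{abstract}

\section{Introduction}

We study two-dimensional steady gravity waves with vorticity over a flat bottom. Kozlov and Kuznetsov \cite{KK} showed that small-amplitude Stokes waves with fixed Bernoulli's constant bifurcate from a shear flow, possibly with counter-currents, at the non-resonant roots of a dispersion equation. Our aim is to follow these waves to the end of the branch and to identify the waves found there.

The main difficulty is the absence of a priori estimates when the flow changes direction and the surface overhangs. We obtain such estimates for all periodic waves, with constants that depend only on the vorticity and on Bernoulli's constant.

\subsection{Statement of the problem}

As in \cite{KK}, gravity and the rate of flow are scaled to unity. The water domain $\mathcal D$ lies between the bottom $Y=0$ and the free surface $\Gamma$, and the stream function satisfies
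\begin{gather}
\Delta\Psi+\omega(\Psi)=0\ \text{ in }\mathcal D,\qquad \Psi=0\ \text{ for }Y=0,\label{p1}\\
\Psi=1,\qquad |\nabla\Psi|^2+2Y=3r\ \text{ on }\Gamma.\label{p2}
\end{gather}
The vorticity distribution $\omega$ is Lipschitz on $\RR$ with constant $L$, and $\Omega$ is its primitive. We put
\[
R=\tfrac32r,\qquad d=R-Y,\qquad q=\sqrt{2d},\qquad p=d-\tfrac12|\nabla\Psi|^2-\Omega(\Psi)+\Omega(1).
\]
Thus $R$ is the level of stagnation, $q$ is the speed on $\Gamma$, and $p$ is the pressure.

A \emph{wave} is a solution, $\Lambda$-periodic in $X$, such that $\Gamma$ is a simple $C^{2,1/2}$-curve in the strip $0<Y<R$ and $\Psi\in C^{2,1/2}(\bar{\mathcal D})$. The curve need not be a graph. On $\Gamma$ the outward normal derivative is $\Psi_n=\eps q$, where $\eps=\pm1$ is constant.

Let $S=\{\zeta=x+\I y:0<y<1\}$ and let $S_1$ be the line $y=1$. There is a conformal map $Z=X+\I Y$ of $S$ onto $\mathcal D$ that takes $S_1$ to $\Gamma$ and satisfies $Z(0)=0$ and $Z(\zeta+P)=Z(\zeta)+\Lambda$ for some $P>0$ (see \cite[Lemma 2.1]{WW}). We write $u=\Psi\circ Z$. Then $Z,u\in C^{2,1/2}(\bar S)$ and $Z'\ne0$ on $\bar S$. Waves with a marked period converge if $P$ converges and $(Z,u)$ converges in $C^2$ on compact subsets of $\bar S$.

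A wave symmetric about $X=0$ is a \emph{Stokes wave} if $Y$ is strictly monotonic along $\Gamma$ between the lines $X=0$ and $X=\Lambda/2$. After a shift by half a period we may assume that the crest lies on $X=0$. We call a Stokes wave \emph{monotone} if $\eps\Psi_X>0$ in $\mathcal D_+=\mathcal D\cap\{0<X<\Lambda/2\}$ and on the free surface of $\mathcal D_+$.

\subsection{Background}

Constantin and Strauss \cite{CS} obtained global branches of unidirectional waves. Critical layers were admitted by Constantin, Strauss and V\u arv\u aruc\u a \cite{CSV} for constant vorticity and by Varholm \cite{Vh} for analytic vorticity. The works closest to ours are the following.

\smallskip
\noindent$\bullet$ Wahl\'en and Weber \cite{WW} treat general vorticity and overhanging profiles for a fixed period. Their alternatives include unbounded norms, degeneration of the conformal map and contact with the bottom. Monotonicity is proved under a spectral assumption.

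\noindent$\bullet$ Kozlov and Lokharu \cite{KL} fix Bernoulli's constant and consider unidirectional flows. For $\omega\ge0$ they obtain extreme or solitary waves as limits. An extreme crest has the angle $120^\circ$ or $180^\circ$.

\noindent$\bullet$ Kozlov and Motygin \cite{KM} construct global curves with fixed Bernoulli's constant for real-analytic $\omega$, allowing critical layers and overhanging.

\noindent$\bullet$ The dichotomy between a corner and a flat crest is due to V\u arv\u aruc\u a \cite{V2} and V\u arv\u aruc\u a and Weiss \cite{VW}, who exclude flat crests under conditions on the vorticity; see also \cite{DY,DPY}. The irrotational case goes back to \cite{AFT,Pl}.

\noindent$\bullet$ Criteria excluding loops are given by Kozlov \cite{Ko}. Loops of fixed period were found for two layers of constant vorticity by Fan, Mao and Wang \cite{FMW}.

\smallskip
We borrow the fixed-point form of the problem from \cite{WW}, the use of the sign of $\Psi_X$ from \cite{CS}, the degree argument from \cite{Ra} and the monotonicity formula from \cite{VW}. Maximum principles for the pressure were applied to rotational waves in \cite{V1,SW}.

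\subsection{Stream solutions}

A \emph{stream solution} $(U,h)$ is a solution with $\Psi=U(Y)$ and $\Gamma=\{Y=h\}$. We put $\kappa=U'(h)$, so that $R=h+\kappa^2/2$. If $\kappa\ne0$, the dispersion equation of \cite{KK} is
\[
\sigma(\tau):=\kappa\gamma'(h,\tau)-\kappa^{-1}+\omega(1)=0,
\]
where $\gamma''+\omega'(U)\gamma=\tau^2\gamma$, $\gamma(0)=0$ and $\gamma(h)=1$. A number $\tau>0$ is a root if and only if $\tau^2$ is one of the simple eigenvalues $\mu_1>\mu_2>\dots$ of the problem
\begin{equation}\label{SL}
G''+\omega'(U)G=\mu G,\qquad G(0)=0,\qquad G'(h)=\big[\kappa^{-2}-\omega(1)/\kappa\big]G(h).
\end{equation}
The eigenfunction $G_j$ has $j-1$ zeros in $(0,h)$, and $G_j(h)\neq0$. Since $\sigma_\tau=2\tau\kappa\int_0^h\gamma^2\,\D Y$ (see \cite[Section 2.4]{KK}), the function $\sigma$ changes sign at each positive root. The number of these roots is denoted by $m$. We use two assumptions.

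\smallskip
\noindent(I) $\kappa\neq0$.

\noindent(II) Zero is not an eigenvalue of \eqref{SL}.

\subsection{Global bifurcation: formulation of main results}

The first theorem requires neither symmetry nor a bound on the period.

\begin{theorem}\label{T1}
There are positive constants $C$, $\delta_0$ and $C_\delta$ $(\delta>0)$, depending only on $r$ and $\omega$, such that every wave has the following properties.

{\rm(i)} $|\nabla\Psi|^2\le C(R-Y)$ in $\mathcal D$, and $Y\ge1/C$ on $\Gamma$.

{\rm(ii)} $p\ge0$ in $\mathcal D\cap\{Y\ge R-\delta_0\}$.

{\rm(iii)} The absolute value of the curvature of $\Gamma$ is at most $C_\delta$ wherever $Y\le R-\delta$.
\end{theorem}

Fix $r$ and $\eps$. In the set of symmetric waves with a marked period, let $\Sigma$ be the closure of those that are not stream solutions. A stream solution with a marked period is a \emph{trivial point}. A \emph{touching wave} is a limit of waves that satisfies all requirements on a wave, except that $Z$ is not injective on $S_1$.

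\begin{theorem}\label{T2}
Let $(U,h)$ satisfy {\rm(I)} and {\rm(II)}, let $\eps=\operatorname{sign}\kappa$, and let $\tau_0$ be any positive root of the dispersion equation. Then $(U,h)$ with the period $2\pi/\tau_0$ belongs to $\Sigma$. For the component $\K$ of $\Sigma$ containing this point, at least one of the following holds:

{\rm(A)} the supremum over $\K$ of the crest height is $R$;

{\rm(B)} the period is unbounded on $\K$;

{\rm(C)} a touching wave is a limit of waves from $\K$;

{\rm(D)} $\K$ is compact and contains another trivial point.

\noindent If none of $2\tau_0,3\tau_0,\dots$ is a root, the non-trivial points of $\K$ near the initial one are Stokes waves.

If $\tau_0$ is the largest root, all non-trivial points of $\K$ are monotone Stokes waves, and the contact in {\rm(C)} occurs above a trough. In case {\rm(D)}, $\K$ then contains another stream solution, and
\begin{equation}\label{parity}
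\textstyle\sum(-1)^m=0
\end{equation}
over the stream solutions in $\K$, provided they all satisfy {\rm(II)}. For the largest root, {\rm(D)} is impossible if $\omega'\le(\pi/R)^2$ almost everywhere.
\end{theorem}

Thus the waves cannot lose regularity before stagnation, reach the bottom, or pinch off a drop of water. At a resonant root the marked period need not be the least one. One might hope to remove (D) or assumption (II). Neither is possible.

\begin{theorem}\label{T3}
Let $\omega(\Psi)=b\Psi$ with $b>0$. There is a stream solution that satisfies {\rm(I)} and has exactly one positive root $\tau_0$, but does not belong to $\Sigma$ with the period $2\pi/\tau_0$. Let $R_b$ be its value of $R$. For every $R$ slightly greater than $R_b$, a compact continuum of monotone Stokes waves joins two stream solutions satisfying {\rm(I)} and {\rm(II)}. Moreover, $bR_b^2\to\pi^2$ as $b\to0$, so the constant $\pi^2$ in Theorem~\ref{T2} is sharp.
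\end{theorem}

Hence (II) must also be added to the hypotheses of \cite[Theorem 1.2]{KK}. The description of the kernel given there leaves out functions independent of $X$.

\subsection{Limiting waves: formulation of main results}

A \emph{limiting wave} is a locally uniform limit on $\bar S$ of horizontal translates of monotone Stokes waves $(Z,u)$. We shall see that its map $Z$ is conformal in $S$. Wherever $Y<R$ in $\bar S$, it is of class $C^2$, has $Z'\ne0$ and satisfies \eqref{p1} and \eqref{p2}. Its surface may touch itself.

Let $Y(x,1)$ be non-constant. A limiting wave is an \emph{extreme Stokes wave} if it is periodic and its crests lie on $Y=R$. It is a \emph{solitary wave} if, up to a shift, $Y(x,1)$ is even and monotonic for $x>0$. It is a \emph{bore} if $Y(x,1)$ is monotonic on $\RR$.

\smallskip
\noindent(III) All stream solutions with the given $r$ satisfy (I), and those with $\operatorname{sign}\kappa=\eps$ satisfy (II).

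\smallskip
For $\omega\in C^1$ this holds for almost all $r$. Indeed, the stream solutions with $\kappa=0$ are at most countable. The others form $C^1$-curves on which (II) fails only at critical points of $r$, so Sard's theorem applies.

\begin{theorem}\label{T4}
Let $\K$ correspond to the largest root, and let {\rm(III)} hold.

{\rm(i)} If {\rm(A)} holds and {\rm(B)} fails, an extreme Stokes wave is a limit of waves from $\K$.

{\rm(ii)} If {\rm(B)} holds, a solitary wave or a bore is a limit of translates of waves from $\K$, and there is a stream solution with the same $r$ and $\eps$ for which $m=0$.

{\rm(iii)} Every surface point of these limiting waves with $Y=R$ is a crest with a corner of $120^\circ$. That is, $(R-Y)/|X-X_0|\to1/\sqrt3$ along $\Gamma$, where $X_0$ is the abscissa of the crest.
\end{theorem}

Flat crests are thus excluded without any condition on the vorticity. The next theorem gives a range of $r$ in which the first case occurs.

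\begin{theorem}\label{T5}
Let $\omega\in C^1$, and let $(U_0,h_0)$ be a stream solution with $U_0'(h_0)=0$ and $U_0'(0)\ne0$. For every $R\ne h_0$ sufficiently close to $h_0$ there is an extreme Stokes wave with $r=2R/3$. Its surface is a graph with corners of $120^\circ$. Between the crests, $\Psi_Y$ has the sign of $\omega(1)(h_0-R)$ on the surface. As $R\to h_0$, we have $\Psi\to U_0$ in $C^1$ on compact subsets of $\{0\le Y<h_0\}$.
\end{theorem}

Just below $h_0$ the sign of $U_0'$ is that of $\omega(1)$. Hence these waves have a counter-current whenever $R>h_0$. We know of no earlier existence result for extreme waves with counter-currents.

For general $r$ we do not decide which alternative occurs. Nor do we show that touching waves or bores actually appear on $\K$.

\section{A priori estimates}

Here we prove Theorem~\ref{T1}. Positive constants $c$, $C$ depend only on $\omega$ and on a compact subinterval of $(0,\infty)$ containing $R$.

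\subsection{The velocity and the pressure}

\begin{lemma}\label{grad}
Every wave satisfies $|\nabla\Psi|^2\le C_1d$, $|\Psi-1|\le Cd^{3/2}$ and $|p|\le C_2d$ in $\mathcal D$. Moreover, $Y\ge c$ on $\Gamma$.
\end{lemma}

\begin{proof}
Let $\varphi(d)=\frac12\log d-A\E^{-Bd}$, where $B=2LR+1$ and $AB\E^{-BR}=L^2R^2+L+1$. Then $\varphi'>0$ and
\begin{equation}\label{phi}
-\varphi''-2LR\varphi'-L\ge1/(4d^2)\quad\text{on }(0,R].
\end{equation}
Let $\log M$ be the maximum of $f=\log|\nabla\Psi|-\varphi(d)$, and suppose that $M$ is large. On $\Gamma$ we have $\E^f\le\sqrt2\,\E^A$. At a maximum point on the bottom we would have $f_Y=\varphi'(R)-\omega(0)/\Psi_Y>0$. Hence the maximum is attained at an interior point.

Integrating vertically from this point up to $\Gamma$ and using $\varphi'>0$, we get $|\Psi-1|\le R|\nabla\Psi|$ at the point. Therefore $\mathbf k=2\omega(\Psi)\nabla\Psi/|\nabla\Psi|^2$ satisfies $|\mathbf k|\le2LR+C/(M\sqrt d)$ there. Where $\nabla\Psi\ne0$, we have almost everywhere
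\[
\Delta\log|\nabla\Psi|=\operatorname{div}\frac{\Delta\Psi\,\nabla\Psi}{|\nabla\Psi|^2}
=-\omega'(\Psi)+\frac{\omega(\Psi)^2}{|\nabla\Psi|^2}+\mathbf k\cdot\nabla\log|\nabla\Psi|.
\]
Thus $\Delta f-\mathbf k\cdot\nabla f\ge-L-\varphi''-|\mathbf k|\varphi'$. By \eqref{phi}, the right-hand side is positive near the maximum point if $M$ is large. This contradicts the strong maximum principle \cite[Theorem 9.6]{GT}, so $M\le C$. The other inequalities follow by integration along vertical segments.
\end{proof}

\begin{lemma}\label{press}
There is $\delta_0\in(0,R)$ such that $p\ge0$ in $\mathcal D\cap\{d\le\delta_0\}$.
\end{lemma}

\begin{proof}
Let $\mathbf e=(0,1)$, $\mathbf g=\nabla p+\mathbf e$ and $\mathcal A=D^2\Psi+\omega(\Psi)I$. Then $\mathbf g=-\mathcal A\nabla\Psi$, $\operatorname{tr}\mathcal A=\omega(\Psi)$ and $\Delta p=2\det\mathcal A$. In particular $p\in C^2(\mathcal D)$. The Cayley--Hamilton theorem gives
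\begin{equation}\label{peq}
|\nabla\Psi|^2\Delta p+2|\mathbf g|^2+2\omega(\Psi)\nabla\Psi\cdot\mathbf g=0.
\end{equation}
Take a smooth convex function $\beta$ such that $\beta=0$ on $[0,1]$, $t\beta''(t)\le1/C_1$ and $\beta(t)/t\to\infty$ as $t\to\infty$. Fix $t_0>1$ with $\beta(t_0)\ge C_2t_0$.

For $t_0\delta_0<R$, the function $p+\delta_0\beta(d/\delta_0)$ is non-negative on the boundary of $\mathcal D\cap\{d<t_0\delta_0\}$. At an interior minimum we would have $\mathbf g=(1+\beta')\mathbf e$ and $\Delta p\ge-1/(C_1d)$. Then \eqref{peq} would give
\[
0\ge-1+2|\mathbf g|^2-C\sqrt{t_0\delta_0}\,|\mathbf g|,\qquad|\mathbf g|\ge1,
\]
which is false for small $\delta_0$. So the function is non-negative, and it equals $p$ for $d\le\delta_0$.
\end{proof}

\subsection{Cross-cuts}

Since $Y$ is harmonic in $S$, Lemma~\ref{grad} gives $cy\le Y\le Ry$. Hence
\begin{equation}\label{bottom}
c\le Z'(x)\le R\quad(x\in\RR),\qquad c\le\Lambda/P\le R.
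\end{equation}
By reflection, $Z$ is univalent for $|y|<1$. Koebe's distortion theorem \cite[Chapter 1]{Po} and the Schauder estimates therefore bound $\log Z'$ in $C^2$ and $u$ in $C^{2,1/2}$ on each substrip $0\le y\le1-t$, $t>0$.

For $\zeta_0\in S_1$ and $0<t<1$, let $H_t=S\cap\{|\zeta-\zeta_0|<t\}$. The boundary of $Z(H_t)$ consists of an arc $\Gamma_t\subset\Gamma$ and a cross-cut of length $\ell(t)$. Let $A(t)$ be the area of $Z(H_t)$.

\begin{lemma}\label{cut}
We have $A(t)\le C/\log(1/t)$. Moreover, there is $t'\in(t,\sqrt t)$ such that
\[
\ell(t')+\int_{\Gamma_{t'}}q\,\D s\le\frac C{\log(1/t)}.
\]
In particular, the oscillation of $Y$ on $H_t$ tends to zero with $t$, uniformly over all waves and all $\zeta_0$.
\end{lemma}

\begin{proof}
The flux of vertical momentum $(-\Psi_X\Psi_Y,\ \Psi_X^2+p)$ is bounded, has divergence $-1$ and is tangent to $\Gamma$. Hence $A(t)\le C\ell(t)$: the cross-cut carries the weight of the water beyond it. The Cauchy--Schwarz inequality gives $\ell(t)^2\le\pi tA'(t)$. Thus $(-1/A)'\ge c/t$, and the bound on $A$ follows.

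Next, $\int_t^{\sqrt t}\ell(s)^2\,\D s/s\le\pi A(\sqrt t)$, which yields $t'$ with $\ell(t')\le C/\log(1/t)$. Integrating \eqref{p1} over $Z(H_{t'})$ gives $\int_{\Gamma_{t'}}q\,\D s\le C(\ell(t')+A(t'))\le C\ell(t')$. This integral controls the oscillation of $d^{3/2}$ on $\Gamma_{t'}$, and the last assertion follows from the maximum principle.
\end{proof}

\subsection{Regularity of the free surface}

\begin{lemma}\label{liou}
Let $Z$ be univalent in the open lower half-plane, with $\log Z'$ Lipschitz on its closure. Let $v$ be harmonic there, $C^1$ up to the boundary, and satisfy $|\nabla v|\le C|Z'|$. If $v=0$ and $v_y=|Z'|$ on $\RR$, then $Z'$ is constant.
\end{lemma}

\begin{proof}
By Koebe's theorem, $|Z'|$ and $1/|Z'|$ grow at most polynomially for $y\le-1$. The Lipschitz condition extends this to $y\le0$. So the odd extension of $v$ is a polynomial, and $|Z'|$ coincides on $\RR$ with a positive polynomial $Q$, whose degree is even.

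The formula $Z'(\zeta)=Q(\zeta)^2/\overline{Z'(\bar\zeta)}$ continues $Z'$ to an entire function of polynomial growth. Hence $Z$ is a polynomial of the odd degree $\deg Q+1$. A polynomial of degree at least three is not univalent in a half-plane.
\end{proof}

\begin{proposition}\label{reg}
For every $\delta>0$ there are $t_\delta,C_\delta>0$ such that, if $d\ge\delta$ at $\zeta_0\in S_1$, then
\[
\|\log Z'\|_{C^{1,1/2}(\bar H_{t_\delta})}+\|u\|_{C^{2,1/2}(\bar H_{t_\delta})}\le C_\delta.
\]
\end{proposition}

\begin{proof}
Put $a=\log|Z'|$. The problem takes the form
\begin{equation}\label{conf}
\Delta u+\E^{2a}\omega(u)=0\ \text{ in }S,\qquad u=1,\quad a=\log(\eps u_y)-\log q\ \text{ on }S_1.
\end{equation}
By Lemma~\ref{cut} there is $t=t(\delta)\le1/2$ such that $d\ge\delta/2$ on $\bar H_t$. We claim that
\[
N=\max_{\bar H_t}\,(t-|\zeta-\zeta_0|)\,|\nabla a(\zeta)|
\]
is bounded. Suppose that $N_n\to\infty$ for a sequence of waves, and let the maxima be attained at $\zeta_n$. Then $M_n=|\nabla a_n(\zeta_n)|\to\infty$, and $|\nabla a_n|\le2M_n$ within the distance $N_n/(2M_n)$ of $\zeta_n$. Bieberbach's inequality $|Z''/Z'|\le4/\operatorname{dist}(\zeta,\partial S)$ shows that the point $\zeta_n'\in S_1$ above $\zeta_n$ is within $4/M_n$ of it.

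Put $l_n=|Z_n'(\zeta_n')|/M_n$. The image of the half-disc of radius $1/M_n$ centred at $\zeta_n'$ has area at least $cl_n^2$. Hence $l_n\to0$ by Lemma~\ref{cut}. On half-discs exhausting the lower half-plane, define
\[
Z_n^*(\xi)=\frac{M_n\,[Z_n(\zeta_n'+\xi/M_n)-Z_n(\zeta_n')]}{Z_n'(\zeta_n')},\qquad
v_n(\xi)=\eps\,\frac{u_n(\zeta_n'+\xi/M_n)-1}{l_n},
\]
and let $a_n^*=\log|Z_n^{*\prime}|$. Then $a_n^*(0)=0$ and $|\nabla a_n^*|\le2$, with $|\nabla a_n^*|=1$ at a point where $|\xi|\le4$. Moreover,
\[
|\nabla v_n|\le C\E^{a_n^*},\qquad\Delta v_n=-\eps l_n\E^{2a_n^*}\omega(u_n).
\]
On $\RR$ we have $v_n=0$, and the normal derivative of $v_n$ is $q_n\E^{a_n^*}$. Since $l_n\to0$, a subsequence of $q_n$ converges in $C^{1,1}_{\rm loc}$ to a constant $q_\infty\ge\sqrt\delta$.

The Schauder estimates bound $v_n$ in $C^{2,1/2}_{\rm loc}$ up to $\RR$. The boundary relation then bounds the harmonic functions $a_n^*$ in $C^{1,1/2}_{\rm loc}$ up to $\RR$. Along a subsequence we obtain limits $Z^*$ and $v$, where $Z^*$ is univalent by Hurwitz's theorem and $Z^{*\prime}$ is not constant. This contradicts Lemma~\ref{liou} for $Z^*$ and $v/q_\infty$, and proves the claim.

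The claim and the bounds on substrips show that $\log Z'$ is bounded and Lipschitz on $H_{t/2}$. The same two Schauder estimates, applied to \eqref{conf}, complete the proof.
\end{proof}

Let $\theta=\operatorname{Im}\log Z'$, which is the inclination angle on $\Gamma$. The curvature is $\theta_s=\theta_x/|Z'|$, so Theorem~\ref{T1} is proved.

\section{Operator form of the problem}

Let $\lambda=2\pi/P$. Let $E$ be the space of pairs $(a,u)\in C^{1/2}(S_1)\times C(\bar S)$ that are even and $P$-periodic in $x$. We identify these spaces for different $\lambda$ by rescaling $x$.

Given $(\lambda,a,u)$, let $\log Z'$ be the periodic holomorphic function in $S$ that is real for $y=0$ and has the real part $a$ on $S_1$. We denote its real part in $S$ also by $a$, and normalise $Z(0)=0$. Let $\Phi$ be the periodic solution of
\[
\Delta\Phi=-\E^{2a}\omega(u),\qquad\Phi|_{y=0}=0,\qquad\Phi|_{y=1}=1.
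\]
Let $\mathcal O\subset(0,\infty)\times E$ be the open set where $Z$ is injective on $\bar S$, and $Y<R$ and $\eps\Phi_y>0$ on $S_1$. On $\mathcal O$ we define
\[
T(\lambda,a,u)=\Big(\big[\log(\eps\Phi_y)-\tfrac12\log(2R-2Y)\big]_{S_1},\ \Phi\Big).
\]
Since $\Phi\in C^{1,3/4}$ and $Y\in C^{1,1/2}$, this map is continuous and locally compact. At a fixed point the Schauder estimates give $u\in C^{2,1/2}$ and $a\in C^{1,1/2}$, with locally uniform bounds. By \eqref{conf}, the fixed points are exactly the symmetric waves with a marked period, and the two topologies on them agree.

A stream solution gives the fixed point $\mathbf u=(\log h,U(hy))$ for all $\lambda$, with $\Lambda=2\pi h/\lambda$. Let $n(\tau)$ be the number of roots of the dispersion equation greater than $\tau$, so that $n(0)=m$.

\begin{lemma}\label{index}
Let {\rm(I)} and {\rm(II)} hold. Then $\mathbf u$ is isolated among stream solutions. If none of $k\lambda/h$, $k=1,2,\dots$, is a root, then $\mathbf u$ is an isolated fixed point of $T(\lambda,\cdot)$ with the Leray--Schauder index
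\[
i(\lambda,\mathbf u)=\prod_{k\ge0}(-1)^{n(k\lambda/h)}.
\]
\end{lemma}

\begin{proof}
The zeros of $U'$ are isolated, so $\omega$ is differentiable at $U(hy)$ for almost all $y$. By dominated convergence, $u\mapsto\omega(u)$ is Fr\'echet differentiable at $U(hy)$ as a map from $C$ to $L^8$. Hence $T(\lambda,\cdot)$ is differentiable at $\mathbf u$.

Its derivative preserves Fourier modes. On $(\alpha,g(y))\cos\nu x$, where $\nu=k\lambda$, it acts as
\[
T_\nu(\alpha,g)=\Big(\frac{\phi'(1)}{h\kappa}+\frac{\hat Y(1)}{\kappa^2},\ \phi\Big),\qquad\hat Y(y)=\frac{h\alpha\sinh\nu y}{\nu\cosh\nu},
\]
with $\hat Y=h\alpha y$ for $\nu=0$. Here
\[
\phi''-\nu^2\phi=-h^2\omega'(U)g-2h\omega(U)\hat Y',\qquad\phi(0)=\phi(1)=0.
\]
The operator $T_\nu$ is continuous in $\nu\ge0$ and tends to zero as $\nu\to\infty$.

Define $G$ by $G(hy)=g(y)-U'(hy)\hat Y(y)$, and let $\tau=\nu/h$. The equation $g=\phi$ is equivalent to
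\[
G''+\omega'(U)G=\tau^2G,\qquad G(0)=0,\qquad G(h)=-\kappa\hat Y(1).
\]
When it holds, the first component of $(I-T_\nu)(\alpha,g)$ equals
\[
-\kappa^{-1}\big\{G'(h)-[\kappa^{-2}-\omega(1)/\kappa]\,G(h)\big\}.
\]
So $I-T_\nu$ is invertible unless $\tau^2$ is an eigenvalue of \eqref{SL}. The case $\nu=0$ gives the first assertion.

Near a positive root the problem for $G$ is uniquely solvable, and the last expression equals $\hat Y(1)\sigma(\tau)/\kappa$. This Schur complement changes sign at the root, and so does the index of $I-T_\nu$. Since that index is $1$ for large $\nu$, it equals $(-1)^{n(\nu/h)}$. The Leray--Schauder formula completes the proof.
\end{proof}

\section{Proof of Theorem \ref{T2}}

\subsection{The vertical velocity}

Let $w=\eps\Psi_X$. It vanishes identically only for stream solutions. On $\Gamma$ we have $w=-q\sin\theta$. Differentiating \eqref{p2} along $\Gamma$, we obtain
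\begin{equation}\label{second}
\Psi_{nn}=\eps q\theta_s-\omega(1),\qquad D^2\Psi(\mathbf n,\mathbf t)=-\frac{\sin\theta}{\eps q},
\end{equation}
where $\mathbf t$ and $\mathbf n$ are the unit tangent and normal. Therefore
\begin{equation}\label{lin}
\Delta w+\omega'(\Psi)w=0,\qquad w_n=\rho w\ \text{ on }\Gamma,\qquad\rho=\theta_s+\frac{\cos\theta}{q^2}-\frac{\eps\omega(1)}q.
\end{equation}
For a symmetric wave, $w$ vanishes on the bottom and on the vertical sides of $\mathcal D_+$. In the variables $(x,y)$, the domain $\mathcal D_+$ becomes $S_+=S\cap\{0<x<P/2\}$, and the coefficients become $\mathcal V=|Z'|^2\omega'(u)$ and $|Z'|\rho$.

\begin{lemma}\label{nodal}
Let non-trivial symmetric waves converge to a wave, where $R$ may vary along the sequence. Along a subsequence, $w_n/\|w_n\|_\infty$ converges in $C^1$ to some $w_*\neq0$, and the following holds.

{\rm(i)} If the limit is non-trivial, $w_*$ is a positive multiple of its function $w$. If it is trivial, $w_*$ is a linear combination of the functions $G_j(hy)\sin k\lambda x$ with $k\ge1$ and $(k\lambda/h)^2=\mu_j$.

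{\rm(ii)} We have $w_*>0$ in $S_+$ if and only if $w_n>0$ in $S_+$ and on its upper side for all large $n$.

{\rm(iii)} For a trivial limit, $w_*$ has constant sign in $S_+$ if and only if $\lambda/h$ is the largest root.
\end{lemma}

\begin{proof}
The functions $\mathcal V_n$ are bounded, and $|Z_n'|\rho_n$ are bounded in $C^{1/2}$. Elliptic estimates give the convergence, and we may assume that $\mathcal V_n\to\mathcal V_*$ weakly-$*$ in $L^\infty$. For a trivial limit, the identity $\mathcal V_n\partial_yu_n=|Z_n'|^2\partial_y[\omega(u_n)]$ shows that $\mathcal V_*=h^2\omega'(U)$ almost everywhere. Separation of variables gives (i).

A non-negative, non-zero solution of \eqref{lin} is positive in $S_+$ and on its upper side, by the strong maximum principle and Hopf's lemma. This gives one implication in (ii). Conversely, if $w_*>0$, the measure $e_n$ of $S_+\cap\{w_n<0\}$ tends to zero. Testing \eqref{lin} with the negative part $w_n^-$ and using the trace and Sobolev inequalities, we get
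\[
\int_{S_+}|\nabla w_n^-|^2\le C\int_{S_+}(w_n^-)^2\le Ce_n^{1/2}\int_{S_+}|\nabla w_n^-|^2.
\]
Hence $w_n^-=0$ for large $n$.

A function of constant sign is not orthogonal to $G_1(hy)\sin\lambda x$, so (i) forces $(\lambda/h)^2=\mu_1$. Conversely, this equality leaves only the term $j=k=1$ in (i). This proves (iii).
\end{proof}

\subsection{Proof of Theorem \ref{T2}}

\emph{The non-compact case.} Suppose that (A) and (B) fail for a component $\K$ of $\Sigma$. By Section 2, $\log Z'$ and $u$ are bounded on $\K$ in $C^{1,1/2}$ and $C^{2,1/2}$, respectively. By \eqref{bottom}, $\lambda$ is bounded below.

It is also bounded above. Indeed, for a non-trivial wave in or near $\K$, testing \eqref{lin} with the odd function $w$ gives
\[
\lambda^2\int_{S_+}w^2\le\int_{S_+}|\nabla w|^2\le C\int_{S_+}w^2.
\]
So every sequence in $\K$ has a convergent subsequence. Its limit is univalent in $S$ by Hurwitz's theorem, and $Z'\ne0$ on $\bar S$. The limit either belongs to $\K$ or is a touching wave. Hence (A), (B) or (C) holds unless $\K$ is compact.

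\emph{The compact case.} Let $\K$ be compact, and let all its stream solutions satisfy (II). By Lemmas \ref{index} and \ref{nodal}(i), $\K$ contains finitely many trivial points $(\lambda_j,\mathbf u_j)$. We claim that
\begin{equation}\label{sum}
\sum_j\big[i(\lambda_j+0,\mathbf u_j)-i(\lambda_j-0,\mathbf u_j)\big]=0.
\end{equation}
As in \cite{Ra}, the locally compact set $\Sigma$ contains a compact, relatively open set $\K'\supset\K$ with no other trivial points. For $\lambda\notin\{\lambda_j\}$, the slice of $\K'$ at the level $\lambda$ is an isolated compact set of fixed points. Let $N(\lambda)$ be its index.

By homotopy invariance, $N$ is locally constant. For the same reason, $N(\lambda)+\sum_{\lambda_j=\lambda_*}i(\lambda,\mathbf u_j)$ does not change when $\lambda$ crosses a value $\lambda_*$. Since $N=0$ for small and for large $\lambda$, \eqref{sum} follows.

Suppose that none of $2\tau_0,3\tau_0,\dots$ is a root. Then the index in Lemma~\ref{index} changes sign at $\lambda=h\tau_0$. So the initial point lies in $\Sigma$, and \eqref{sum} gives (D) if $\K$ is compact. Near this point Lemma~\ref{nodal}(i) leaves only the term $k=1$. The $C^1$-convergence shows that $\sin\theta$ has constant sign for $0<x<P/2$, so these waves are Stokes waves.

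For a general $\tau_0$, let $k$ be the largest integer for which $k\tau_0$ is a root. The preceding argument applies to $k\tau_0$. Multiplying the marked periods by $k$ embeds its continuum in $\Sigma$ as a closed connected set through the initial point. This again gives (D) if $\K$ is compact.

\emph{The largest root.} Consider the points of $\Sigma$ that are either monotone Stokes waves or trivial points at which $\lambda/h$ is the largest root. By Lemma~\ref{nodal} they form an open and closed subset of $\Sigma$, which therefore contains $\K$. In particular, each stream solution occurs in $\K$ with only one period. By Lemma~\ref{index} its term in \eqref{sum} is $2(-1)^m$, which proves \eqref{parity}.

Let $\omega'\le(\pi/R)^2$. The function $G_2$ vanishes at some $Y_1\in(0,h)$, so $\mu_2\le(\pi/R)^2-(\pi/Y_1)^2<0$. Thus every stream solution in $\K$ satisfies (II) and has $m=1$, and \eqref{parity} cannot hold.

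Finally, for a touching limit we have $w\ge0$, and hence $w>0$. So $Y(x,1)$ is strictly decreasing on $(0,P/2)$, and contact can occur only between symmetric points, on $X=0$ or $X=\Lambda/2$. The part of the line $X=0$ below the crest lies in $Z(S)$, which is disjoint from $Z(S_1)$ by univalence. Hence the contact is above a trough. \qed

\section{Proof of Theorem \ref{T4}}

\subsection{Monotone waves near the level of stagnation}

Consider a monotone Stokes wave. Let $\chi$ be a Lipschitz function vanishing on the bottom and on the vertical sides of $\mathcal D_+$. Then
\begin{equation}\label{stab}
\int_{\Gamma\cap\partial\mathcal D_+}\rho\chi^2\,\D s\le\int_{\mathcal D_+}\big(|\nabla\chi|^2-\omega'(\Psi)\chi^2\big)\,\D X\,\D Y.
\end{equation}
For $\chi$ vanishing near these three sides, this follows by testing \eqref{lin} with $\chi^2/w$. The general case follows by density.

\begin{lemma}\label{crest}
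On the descending half of a monotone Stokes wave, $q\cos\theta$ is positive and non-decreasing as long as $d<\delta_0$. In particular, this part of $\Gamma$ is a graph. Moreover, there is $\delta_1>0$ such that $X\le Cd$ at all points of the descending half with $d\le\delta_1$.
\end{lemma}

\begin{proof}
By \eqref{second} and Lemma~\ref{press}, $\cos\theta+q^2\theta_s=-p_n\ge0$ where $d<\delta_0$. Since $qq_s=-\sin\theta\ge0$, we have
\[
(q\cos\theta)_s=-q^{-1}\sin\theta\,(\cos\theta+q^2\theta_s)\ge0.
\]
At the crest $\theta=0$, so the first assertion follows.

Let $\delta_1<\delta_0/2$ be so small that $q|\omega(1)|\le1/2$ for $d\le\delta_1$. Take a point of the descending half with $X=X_0$ and $d=d_0\le\delta_1$. We may assume that $d_0\le X_0$. Put $H=\min\{X_0,\delta_0/2\}$, and use \eqref{stab} with
\[
\chi=g(d)\sin(\pi X/X_0)\quad\text{for }X<X_0,\qquad\chi=0\quad\text{otherwise}.
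\]
Here $g=1$ for $d\le d_0$, $g=0$ for $d\ge d_0+H$, and $g$ is linear in between. The right-hand side of \eqref{stab} is at most $C(1+X_0)$.

The support of $\chi$ lies in $\{d<\delta_0\}$, so it meets $\Gamma$ only along the arc from the crest to the chosen point. On this arc $\D s\le\D X+|\D Y|$ and $|\D Y|/q=\D q$. Therefore
\[
\rho\,\D s\ge\D\theta+\frac{\D X}{2q^2}-|\omega(1)|\,\D q.
\]
Since $|\theta|<\pi/2$, we have $\int\chi^2\,\D\theta=-\int\theta\,\D(\chi^2)\ge-\pi$. Also $q^2\le2d_0$. Hence $X_0/(8d_0)\le C(1+X_0)$, and so $X_0\le Cd_0$ if $\delta_1$ is small.
\end{proof}

\subsection{Compactness and the corner}

\begin{lemma}\label{comp}
Consider monotone Stokes waves with a fixed $R$, translated to $Z_n(\zeta+x_n)-Z_n(x_n)$ and $u_n(\zeta+x_n)$, where $x_n\in\RR$. A subsequence converges locally uniformly on $\bar S$, and locally in $C^2$ where the limit has $Y<R$. The limit has the properties stated in Section 1.5. Every point at which $Y=R$ is a limit of crests.
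\end{lemma}

\begin{proof}
Take $t'$ from Lemma~\ref{cut} with $t$ small. If $d<\delta_0$ on $\Gamma_{t'}$, then $X$ is monotonic along this arc, and its oscillation there is at most $\ell(t')$. Otherwise $d\ge\delta_0/2$ on $\Gamma_{t'}$, and the length of this arc is at most $C/\log(1/t)$. By the maximum principle and the bounds on substrips, the maps $Z_n$ are equicontinuous on $\bar S$.

Extended by $1$ above $\Gamma$, the functions $\Psi_n$ are uniformly Lipschitz. Hence the $u_n$ are equicontinuous too. The limit $Z$ is non-constant by \eqref{bottom}, so it is univalent. Proposition~\ref{reg} gives the $C^2$-convergence.

Suppose that $Y=R$ at a point of $S_1$ that is not a limit of crests. Apply Lemma~\ref{crest} between this point and the nearest crest. It shows that $Z$ is constant on an interval of $S_1$, which is impossible.
\end{proof}

\begin{lemma}\label{corner}
An isolated point of $S_1$ at which a limiting wave has $Y=R$ corresponds to a corner of $120^\circ$.
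\end{lemma}

\begin{proof}
Place the crest at $X=0$ and put $z=(X,Y-R)$. In the limit $w\ge0$ and $w\not\equiv0$, so $Y$ is strictly monotonic on either side of the crest. By Lemma~\ref{crest}, near the crest $\mathcal D=\{|X|<f(d)\}$, where $f$ is non-decreasing and $f(d)\le Cd$.

Let $v=\eps(1-\Psi)$ in $\mathcal D$ and $v=0$ outside. Then $|v|\le Cd^{3/2}$ and $|\nabla v|\le Cd^{1/2}$, and in the sense of distributions
\begin{equation}\label{meas}
\Delta v=\eps\omega(\Psi)\mathbf 1_{\mathcal D}+q\,\D s|_\Gamma.
\end{equation}
Following \cite{VW}, consider the bounded function
\[
W(t)=t^{-3}\int_{\mathcal D\cap\{|z|<t\}}(|\nabla v|^2+2d)-\frac32t^{-4}\int_{|z|=t}v^2.
\]
The field $(|\nabla v|^2+2d)z-2(z\cdot\nabla v)\nabla v$ is tangent to $\Gamma$, and its divergence in $\mathcal D$ is $6d-2(z\cdot\nabla v)\Delta v$. Apply the divergence theorem to this field and to $v\nabla v$. Since $\Delta v$ is bounded in $\mathcal D$, we get
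\[
W'(t)=2t^{-5}\int_{|z|=t}\big(z\cdot\nabla v-\tfrac32v\big)^2+O(t^{-1/2}).
\]
Hence $|z|^{-5}(z\cdot\nabla v-\frac32v)^2$ is integrable near $z=0$. Its integral is invariant under the scaling $v_t(z)=t^{-3/2}v(tz)$. Therefore every locally uniform limit $v_0$ of $v_t$ as $t\to0$ is homogeneous of degree $3/2$.

By \eqref{meas}, $\Delta v_t$ is a positive measure plus $O(t^{1/2})$. This measure gives mass at least $2\sqrt2$ to the fixed compact set $\{1\le d\le2,\ |X|\le Cd\}$. Hence $v_0\not\equiv0$.

The function $v_0$ is harmonic where it is non-zero. So each component of $\{v_0\ne0\}$ is a sector of opening $2\pi/3$. Only one such sector fits in the half-plane $d>0$, and by symmetry it is $\{|X|<\sqrt3\,d\}$.

Along a subsequence, the monotonic functions $f(td)/t$ converge pointwise to some $f_0$. The function $v_0$ vanishes outside the closure of $\{|X|<f_0(d)\}$ and is harmonic in the interior of this set. As $v_0$ is not harmonic across the sides of the sector, $f_0(d)=\sqrt3\,d$. Thus $f(d)/d\to\sqrt3$.
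\end{proof}

\subsection{Proof of Theorem \ref{T4}}

By (III), the stream solutions with the given $r$ and $\eps$ form a compact set. It is finite by Lemma~\ref{index}. Hence the sequences in (A) and (B) may be taken to consist of monotone Stokes waves.

(i) Let the crest heights tend to $R$ and let $P_n$ be bounded. Apply Lemma~\ref{comp} with $x_n=0$. If $P_n\to0$, the limit has $Z=R\zeta$ and $u$ independent of $x$. By Lemma~\ref{grad} it is a stream solution with $\kappa=0$, which is excluded. So the limit has a positive period, and $Y=R$ exactly at its crests.

(ii) Let $P_n\to\infty$. The variation of $Y(x,1)$ over $(0,P_n/2)$ is at most $R$. Horizontal sections of $\mathcal D_+$ are intervals and $\Psi$ is bounded, so $\int_{\mathcal D_+}|\Psi_X|\le C$. Hence there are intervals in $(0,P_n/2)$, of lengths tending to infinity, over which both quantities tend to zero. Centring at their midpoints, we obtain a stream solution as a limit.

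For this stream solution, pass to the limit in \eqref{stab}, written in the variables $(x,y)$. The coefficients converge as in Lemma~\ref{nodal}. Take $\chi=G_1(hy)\chi_0(x/t)$ with $\chi_0\in C_0^\infty(\RR)$, and let $t\to\infty$. This gives $\mu_1\le0$, so $m=0$, and $\mu_1<0$ by (III).

Suppose that all limits of translates are stream solutions. There are finitely many of them, and translates depend continuously on $x_n$. So all limits along our subsequence coincide with the one just found. Centre at a maximum point of $|w_n|$. Then $w_n/\|w_n\|_\infty$ converges, along a subsequence, to a bounded non-zero solution $w_*$ of \eqref{lin} for this stream solution.

The bounded functions $c_j(x)=\int_0^1w_*G_j(hy)\,\D y$ satisfy $c_j''=-h^2\mu_jc_j$ with $\mu_j<0$. Hence they all vanish, a contradiction.

So for some $x_n\in[0,P_n/2]$ the limit is not a stream solution. Its surface is not flat, since otherwise $w$ would have zero Cauchy data there and vanish by unique continuation. The limit is a solitary wave if $x_n$ or $P_n/2-x_n$ stays bounded. It is a bore if both tend to infinity.

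(iii) In both cases the limits of crests are isolated. The assertion follows from Lemmas \ref{comp} and \ref{corner}. \qed

\section{Proof of Theorem \ref{T5}}

Let $F(\kappa,h)$ be the value at $Y=0$ of the solution of $U''+\omega(U)=0$ with $U(h)=1$ and $U'(h)=\kappa$. Then $F\in C^1$ and $F(0,h_0)=0$. We have $\omega(1)\ne0$, since otherwise $U_0\equiv1$. The function $-U_0'/\omega(1)$ solves the linearised equation with the Cauchy data $(0,1)$ at $h_0$. Hence
\[
F_\kappa(0,h_0)=-U_0'(0)/\omega(1)\ne0,\qquad F_h(0,h_0)=-U_0'(0)\ne0.
\]
Stream solutions are the zeros of $F(\kappa,R-\kappa^2/2)$. For $R$ near $h_0$ this function has exactly one small zero, and $\kappa\sim\omega(1)(h_0-R)$. In particular, no stream solution has $\kappa=0$ when $R\neq h_0$.

The derivative of $U$ with respect to $\kappa$, taken at fixed $R$, satisfies the equation in \eqref{SL} with $\mu=0$ and the condition at $h$. It does not vanish at $Y=0$, so (II) holds. Also $\mu_1>0$, because $\kappa^{-2}-\omega(1)/\kappa\to+\infty$ as $\kappa\to0$. Let $\K$ be the continuum corresponding to the largest root.

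Let $\delta_2\le\delta_1$ be small. Consider a monotone Stokes wave whose values $d_c$ and $d_t$ of $d$ at the crest and at the trough satisfy $d_t\le\delta_2$. By Lemma~\ref{crest}, $\Gamma$ is a graph and $\Lambda\le Cd_t$. Put $J=\Lambda^{-1}\int q\,\D s$, where the integral is over one period of $\Gamma$. Then $d_c\le J^2/2$ and
\[
\sqrt{d_t}\,(d_t-d_c)\le2\int_{d_c}^{d_t}\sqrt{2t}\,\D t\le\Lambda J\le Cd_tJ.
\]
Hence $d_t\le CJ^2$.

For $0\le Y\le Y_t=R-d_t$, let $\bar\Psi(Y)$ be the mean of $\Psi$ over a period. Integrating \eqref{p1} above the level $Y_t$ and using Lemma~\ref{grad}, we get
\[
\bar\Psi(Y_t)=1+O(d_t),\qquad\bar\Psi'(Y_t)=\eps J+O(d_t),\qquad J\le C\sqrt{d_t}.
\]
Since $|\Psi-\bar\Psi|\le C\Lambda$, we also have $\bar\Psi''+\omega(\bar\Psi)=O(d_t)$ and $\bar\Psi(0)=0$. Gronwall's inequality gives $F(\eps J,R)=O(J^2)$. As $F_\kappa(0,h_0)\neq0$, it follows for small $\delta_2$ and $|R-h_0|$ that
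\begin{equation}\label{trap}
J\le C|R-h_0|,\qquad\Lambda+d_t\le C(R-h_0)^2.
\end{equation}

Fix such a $\delta_2$, and let $R$ be close to $h_0$. By \eqref{trap}, no monotone Stokes wave has $d_t=\delta_2$. The only stream solution with $d_t\le\delta_2$ is the initial one, for which $d_t<\delta_2$. Since $\K$ is connected, $d_t<\delta_2$ on $\K$. This excludes (B) and (D).

If (A) failed, Lemma~\ref{crest} would bound $\cos\theta$ below on $\K$ by a positive constant, which would exclude (C) too. So (A) holds. The proof of Theorem~\ref{T4}(i) needs only the absence of stream solutions with $\kappa=0$, and it yields an extreme Stokes wave. Its crests are corners by Lemma~\ref{corner}.

On its descending half, $q\cos\theta$ is non-negative and non-decreasing. It cannot vanish on an initial arc, because that arc would lie on the line $X=0$ below the crest. So the surface is a graph, and $\Psi_Y=\eps q\cos\theta$ has the sign of $\kappa$ on it. Finally, \eqref{trap} and Gronwall's inequality give $\Psi\to U_0$ locally uniformly. Elliptic estimates improve this to $C^1$. \qed

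\section{Examples}

\subsection{Constant positive vorticity}

Let $\omega=b>0$. For stream solutions $\kappa=1/h-bh/2$, so $\kappa\le0$ if and only if $h\ge h_0=\sqrt{2/b}$. In this range $R=h+\kappa^2/2$ increases from $h_0$ to infinity. Hence for every $R>h_0$ there is exactly one stream solution with $\kappa\le0$, and it has a counter-current below its surface.

For this solution $\kappa^{-2}-b/\kappa>1/h$, so $\mu_1>0>\mu_2$. Thus (I)--(III) hold with $\eps=-1$, and there is no stream solution with this $\eps$ and $m=0$. Theorems \ref{T2}, \ref{T4} and \ref{T5} give the following.

\begin{proposition}
Let $\omega=b>0$ and $R>\sqrt{2/b}$. The Stokes waves bifurcating from the flow with a counter-current have bounded periods. Among their limits there is an extreme Stokes wave with corners of $120^\circ$ or a touching wave. The former exists for all $R$ sufficiently close to $\sqrt{2/b}$.
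\end{proposition}

\subsection{Linear positive vorticity}

Let $\omega(\Psi)=b\Psi$ with $b>0$. Theorem~\ref{T5} applies to $U_0=(-1)^j\sin\sqrt b\,Y$ with $\sqrt b\,h_0=(j+\frac12)\pi$, $j=0,1,\dots$. This gives extreme waves with arbitrarily many counter-currents.

\begin{proof}[Proof of Theorem \ref{T3}]
For $\sqrt b\,h\in(\pi,3\pi/2)$ we have the stream solutions
\[
U=\frac{\sin\sqrt b\,Y}{\sin\sqrt b\,h},\qquad\kappa(h)=\sqrt b\cot\sqrt b\,h>0,\qquad R=\mathcal R(h):=h+\tfrac12\kappa(h)^2.
\]
Here $\mathcal R'=1-\kappa(\kappa^2+b)$ and $\mathcal R''=(3\kappa^2+b)(\kappa^2+b)$. So $\mathcal R$ has a unique minimum $R_b=\mathcal R(h_b)$, at which $\kappa=\kappa_b$ with $\kappa_b(\kappa_b^2+b)=1$. As $b\to0$ we have $\kappa_b\to1$, and therefore $\sqrt b\,R_b\to\pi$.

Zero is an eigenvalue of \eqref{SL} exactly when $\kappa^{-2}-b/\kappa=\kappa$, that is, when $h=h_b$. Its eigenfunction $\sin\sqrt b\,Y$ has one interior zero. Thus for $h=h_b$ we have $\mu_2=0$, and there is exactly one positive root $\tau_0=\sqrt{\mu_1}$. Multiply \eqref{SL} by $G_1$, integrate, and use $\kappa_bG_1(h_b)^2\le\int(G_1'^2+\kappa_b^2G_1^2)$. This gives $\tau_0^2\le b+\kappa_b^2$, and hence
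\begin{equation}\label{gap}
\mathcal R''(h_b)>\kappa_b^2\tau_0^2.
\end{equation}

Let $\mathbf z$ be the corresponding trivial point with the period $2\pi/\tau_0$. Consider non-trivial symmetric waves close to $\mathbf z$, with $R$ close to $R_b$. Their surfaces are graphs $Y=\eta(X)$. Let $\langle\cdot\rangle$ denote the mean over a period. Green's formula for $\Psi$ and $\sin\sqrt b\,Y$ gives
\[
\Big\langle\sin(\sqrt b\,\eta)\,\big[q\sqrt{1+\eta'^2}-\kappa(\eta)\big]\Big\rangle=0.
\]
Since $q^2-\kappa(\eta)^2=2[R-\mathcal R(\eta)]$, this implies
\[
[\mathcal R''(h_b)+o(1)]\,\langle(\eta-h_b)^2\rangle-[\kappa_b^2+o(1)]\,\langle\eta'^2\rangle=[2+o(1)]\,(R-R_b)
\]
as the wave tends to $\mathbf z$ and $R\to R_b$. By Lemma~\ref{nodal}(i), the normalised slope $\eta'$ tends to $\pm\sin\tau_0X$. Hence $\langle\eta'^2\rangle\le[\tau_0^2+o(1)]\langle(\eta-h_b)^2\rangle$, and \eqref{gap} yields
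\begin{equation}\label{ell}
\langle(\eta-h_b)^2\rangle\le C(R-R_b).
\end{equation}
For $R=R_b$ there are therefore no non-trivial waves near $\mathbf z$. This is the first assertion.

Let $\mathcal N\subset\mathcal O$ be a small closed ball centred at $\mathbf z$, such that \eqref{ell} holds in a neighbourhood of $\mathcal N$ and $T$ is compact on $\mathcal N$. For $R$ slightly greater than $R_b$, exactly two stream solutions occur in $\mathcal N$. Both satisfy (I) and (II), and the trivial points at their largest roots are close to $\mathbf z$.

Suppose that $\Sigma$ meets $\partial\mathcal N$ for a sequence $R\downarrow R_b$. By compactness and \eqref{ell}, non-trivial waves then converge to a point of $\partial\mathcal N$ with $\eta\equiv h_b$. This point is trivial by unique continuation. By Lemma~\ref{nodal}(i) its period is $2\pi/\tau_0$, so it equals $\mathbf z$, a contradiction.

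Hence, for $R$ close to $R_b$, the continuum issuing from either stream solution stays in $\mathcal N$ and is compact. By Theorem~\ref{T2} it contains the other one.
\end{proof}

\end{document}
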